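\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[unicode]{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{\bf Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\Sel}{Sel}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\bG}{\mathbf G}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\loc}{\mathrm{loc}}
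\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\kp}{\mathfrak p}
\newcommand{\kq}{\mathfrak q}
\newcommand{\kc}{\mathfrak c}
\newcommand{\kg}{\mathfrak g}
\newcommand{\kP}{\mathfrak P}
\newcommand{\kQ}{\mathfrak Q}
\newcommand{\mainresultpart}[1]{\par\addvspace{\baselineskip}%
  \noindent{\bfseries #1}\par\nobreak\addvspace{0.4\baselineskip}}

\begin{document}
\title[The big $R=\T$ theorem for all primes]{Modular points and the big $R=\T$ theorem for all primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every prime $p$ and every odd semisimple two-dimensional mod $p$ Galois representation of $\Q$, the universal odd pseudo-deformation ring is isomorphic to the $p$-adic big Hecke algebra. In particular, this ring is reduced and $p$-torsion free, and modular points are Zariski dense in its spectrum. We also show that it is Gorenstein of dimension $4$. The primes $2$ and $3$ and scalar residual representations are included. The proof rests on a structure theorem valid over every totally real field: the components of the odd pseudo-deformation space have at least the expected dimension, the space is connected in one dimension less, and it is Gorenstein whenever its dimension is the expected one.
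\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a prime $p$, a finite set $\Sigma$ of primes with $p\in\Sigma$, and a continuous semisimple representation $\bar\rho:G_{\Q,\Sigma}\to\GL_2(\F)$ over a finite field of characteristic $p$. Assume that $\det\bar\rho(c)=-1$ for a complex conjugation $c$; this is automatic if $p=2$. Two rings are attached to these data. The first is the universal ring $R$ of odd pseudo-deformations of $\bar\rho$. The second is the local factor $\T$ of the $p$-adic Hecke algebra of modular forms of all weights, at a sufficiently deep level supported on $\Sigma\setminus\{p\}$. The Galois representations of eigenforms give a surjection $R\to\T$, and the big $R=\T$ problem asks whether it is bijective.

Three things could prevent this: a component of $\Spec R[1/p]$ in which modular points are not dense, a component of $\Spec R$ of characteristic $p$, and nilpotent elements of $R$. In this article we exclude all three, with no hypothesis on $p$ or $\bar\rho$.

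\subsection{Previous work}
For irreducible $\bar\rho$, the first results are due to Gouv\^ea and Mazur \cite{GM98}, who introduced the infinite fern and treated unobstructed problems. B\"ockle \cite{Boc01} allowed obstructions by finding a smooth modular point on each component. Emerton \cite{Eme11b} and Allen \cite{All19} developed this method. These results assume a Taylor--Wiles hypothesis and restrict $\bar\rho|_{G_{\Q_p}}$. For reducible $\bar\rho$, Deo \cite{Deo23} obtained results when a certain Galois cohomology group is cyclic.

Our starting point is the work of X.~Zhang \cite{Zha25}, which builds on that of Pan \cite{Pan22a}. For odd $p$, Zhang proves that all components of $\Spec R$ have dimension $4$ and characteristic zero. He proves the density of modular points except in two situations:
\begin{itemize}
\item $(\bar\rho|_{G_{\Q_p}})^{\mathrm{ss}}$ is a twist of $1\oplus\omega$;
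\item $p=3$ and $\bar\rho|_{G_{\Q_3}}$ is absolutely irreducible.
\end{itemize}
See \cite[Theorem 1.2.1, Propositions A.5.2 and A.5.4]{Zha25}. Whether $R$ is reduced for reducible $\bar\rho$ is left open in \cite[Remark 1.2.8]{Zha25}.

For $p=2$, a preprint of OpenAI \cite{OAI26a} shows that every odd, absolutely irreducible, finitely ramified representation \emph{in characteristic zero} occurs in the Hecke algebra of some odd level, possibly involving auxiliary primes. A companion preprint \cite{OAI26b} shows that the $2$-adic Hecke algebra is equidimensional of dimension $4$. These two theorems do not address torsion deformations, components of characteristic $2$, or nilpotents.

\subsection{Main results}\label{sec:main}
Let $\cO$ be the ring of integers of a finite extension of $\Q_p$, with residue field $\F$. A pseudo-representation, with trace $t$ and determinant $d$, is called \emph{odd} if $t(c)=0$ and $d(c)=-1$ for every complex conjugation $c$. For $p>2$ every pseudo-deformation of $\bar\rho$ is odd. For $p=2$ this is a real condition, and it is satisfied over $\T$.

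\mainresultpart{Part I: The big $R=\T$ theorem}

Fix a level
\[
N=\prod_{\ell\in\Sigma\setminus\{p\}}\ell^{n_\ell},\qquad n_\ell\ge 2+\operatorname{Sw}_\ell(\bar\rho),
\]
where $\operatorname{Sw}_\ell$ is the Swan conductor. Let $\T=\T(N)_{\bar\rho}$ be the factor attached to $\bar\rho$ of the big Hecke algebra of level $\Gamma_1(N)$; see Section \ref{sec:emerton}.

\begin{thm}\label{thm:main}
For every prime $p$ and every $\bar\rho$ as above, the natural map $R\to\T$ is an isomorphism. The ring $R$ is reduced, $\cO$-flat and Gorenstein of dimension $4$, and the classical eigenforms of level $N$ are Zariski dense in $\Spec R$.
\end{thm}

Thus every odd deformation of $\bar\rho$, over any Artinian or complete local coefficient ring, comes from a homomorphism out of $\T(N)$. For coefficients in $\overline\Q_p$ this gives pro-modularity with prescribed tame primes, as predicted in \cite[Conjecture 2.9 and Conjecture 2.12]{Eme11a} together with the dimension formula. The classicality theorem of Pan and Pa\v sk\=unas--Tung then has the following consequence.

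\begin{cor}\label{cor:weight-one}
Let $p$ be any prime, and let $\rho:G_\Q\to\GL_2(\overline\Q_p)$ be continuous, odd, irreducible and finitely ramified. If $\rho|_{G_{\Q_p}}$ is Hodge--Tate of weights $\{0,0\}$, then $\rho$ comes from a cuspidal eigenform of weight one.
\end{cor}

For $p\ge5$ this is \cite[Theorem 1.2.2]{Zha25}, and for $p=2$ it can also be deduced from \cite{OAI26a}. The corollary supplies the cases at $p=3$ left open in \cite{Zha25}.

\mainresultpart{Part II: The structure of pseudo-deformation rings}

The next result uses no automorphic input.

\begin{thm}\label{thm:structure}
Let $F$ be a totally real field, $p$ any prime, and $\Sigma$ a finite set of finite places of $F$ containing those above $p$. Let $R_F$ be the universal odd pseudo-deformation ring of a totally odd semisimple representation $\bar\rho:G_{F,\Sigma}\to\GL_2(\F)$. Put $\delta=2+2[F:\Q]$.
\begin{enumerate}
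\item Every irreducible component of $\Spec R_F$ has dimension at least $\delta$.
\item If the components are divided into two non-empty classes, with unions $Z_1$ and $Z_2$, then $\dim(Z_1\cap Z_2)\ge\delta-1$.
\item If $\dim R_F=\delta$, then $R_F$ is Gorenstein.
\end{enumerate}
\end{thm}

Over certain abelian fields, \cite[Theorem 5.5.1]{Zha25} identifies the reduced union of the large components with a reduced Hecke algebra. Theorem \ref{thm:structure} removes both qualifications.

\begin{cor}\label{cor:totally-real}
Let $p$ be odd and totally split in an abelian totally real field $F$ of even degree. Let $\bar\chi:G_{F,\Sigma}\to\F^\times$ be a totally odd character which extends to $G_\Q$, with $\bar\chi|_{G_{F_v}}\ne\omega^{\pm1}$ for all $v|p$, and let $\chi$ be a de Rham lift. Then the pseudo-deformation ring $R_F^\chi$ of $1\oplus\bar\chi$ with determinant $\chi$ is reduced and Gorenstein of dimension $1+2[F:\Q]$. It is isomorphic to the quaternionic Hecke algebra $\T_\psi(U^p)_{\mathfrak m}$ of \cite[Theorem 5.5.1]{Zha25}.
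\end{cor}

We now describe the proofs. For Theorem \ref{thm:structure}, we write $R_F$ as a quotient of the completed ring of invariants of $n$ matrices of size $2$. The Euler characteristic formula shows that, apart from the conditions at infinity, at most $n-2$ matrix equations are needed. Each equation gives a variant of the Gulliksen--Neg\aa rd complex \cite{GN72}. The invariants of the tensor product of these complexes are modules of covariants, and the bound $n-2$ is what makes them Cohen--Macaulay.

By part (3) and the vanishing theorem of Newton--Thorne \cite{NT23}, Theorem \ref{thm:main} reduces to showing that every component of $\Spec R$ lies in $\Spec\T$. For odd $p$ we find a crystalline point on each component. Instead of intersecting with the ordinary locus, we attach to the component a module of positive rank over an Iwasawa algebra. The dimension count goes back to \cite[Section 3.6]{Pan22a}, and the passage from positive rank to a de Rham point is the mechanism used at $p=2$ in \cite{OAI26a}.

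For $p=2$, the components of characteristic zero are handled by \cite{OAI26a}, and the main task is to exclude components of characteristic $2$. By part (2), some such component would meet $\Spec\T$ at a one-dimensional prime with large image. We patch at that prime, following the idea of Skinner--Wiles \cite{SW99} and Pan \cite{Pan22a}. We patch the Hecke algebras themselves, directly over $\Q$, and use a form of Taylor's Ihara avoidance \cite{Tay08}.

\begin{rem}
Besides published results, the proof of Theorem \ref{thm:main} uses theorems from the preprints \cite{Zha24,Zha25} when $p$ is odd, and from the preprint \cite{OAI26a} when $p=2$. They are stated in Theorems \ref{thm:inputs} and \ref{thm:openai}. Theorem \ref{thm:structure} is independent of them. We do not prove that $\dim R_F=\delta$ for a general totally real field.
\end{rem}

Section \ref{sec:def} proves Theorem \ref{thm:structure}, and Section \ref{sec:hecke} collects what we need about Hecke algebras. Sections \ref{sec:odd} and \ref{sec:two} prove the density of modular points for odd $p$ and for $p=2$. Section \ref{sec:end} deduces Theorem \ref{thm:main} and the corollaries.

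\subsection{Notations}
We write $K$ for the fraction field of $\cO$ and $\varpi$ for a uniformizer. Our rings commute with finite extensions of $\cO$ and our conclusions descend, so we enlarge $\cO$ whenever convenient. A CNL ring is a complete noetherian local ring. The dimension of a prime $\kp$ of a ring $A$ is $\dim A/\kp$. The $p$-adic cyclotomic character is $\varepsilon$, and $\omega$ is its reduction. We write $G_v$ and $I_v$ for decomposition and inertia groups, $\rec_v$ for the local reciprocity map, and $h^i$ for the dimension of $H^i$.

A \emph{pseudo-representation} of a profinite group $G$ is a continuous two-dimensional determinant in the sense of Chenevier. By \cite[Lemma 1.9]{Che14}, it is a pair $(t,d)$ of continuous functions, with $d$ a character, such that
\[
t(1)=2,\qquad t(gh)=t(hg),\qquad t(gh)+d(g)t(g^{-1}h)=t(g)t(h).
\]
It factors through the quotient by its \emph{kernel}, the group of all $g$ with $d(g)=1$ and $t(gh)=t(h)$ for every $h$. For a point $x$ of a pseudo-deformation space, $\rho_x$ is the corresponding semisimple representation over an algebraic closure of the residue field.

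\section{Galois deformation theory}\label{sec:def}

In this section, $p$ is arbitrary and we prove Theorem \ref{thm:structure}.

\subsection{Preliminaries in commutative algebra}
The following proposition combines the arguments behind Hartshorne's connectedness theorem and the acyclicity lemma of Peskine--Szpiro.

\begin{prop}\label{prop:CA}
Let $P$ be a Gorenstein CNL ring and $A\ne0$ a quotient of $P$. Let $C=(C_e\to\dots\to C_0)$ be a complex of maximal Cohen--Macaulay $P$-modules with $H_0(C)\cong A$ and $C_e\cong P$. Assume that all its homology is supported on $\Spec A$. Then the three assertions of Theorem \ref{thm:structure} hold for $A$, with $\delta=\dim P-e$.
\end{prop}

\begin{proof}
Place $C$ in cohomological degrees $[-e,0]$. The local cohomology of each $C_k$ along a closed subset vanishes below the codimension of that subset. Hence, for $Z\subset\Spec A$ closed and $\kp\in\Spec A$,
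\begin{equation}\label{eq:depth}
H^i_Z(C)=0\ \ (i<\delta-\dim Z),\qquad H^i_{\kp}(C_\kp)=0\ \ (i<\delta-\dim A/\kp).
\end{equation}

(1) If $\kp$ is a minimal prime of $A$, the homology of $C_\kp$ has finite length. So $H^0_\kp(C_\kp)=A_\kp\ne0$, and $\dim A/\kp\ge\delta$.

(2) Suppose that $Z=Z_1\cap Z_2$ has dimension at most $\delta-2$, and put $U=\Spec P\setminus Z$. By \eqref{eq:depth}, $A\cong H^0(U,C)$. On $U$, the cohomology sheaves of $C$ are supported on the disjoint closed sets $Z_1\setminus Z$ and $Z_2\setminus Z$. This decomposes $H^0(U,C)$ as a sum of two $P$-modules, the $i$-th of which is non-zero at the generic points of $Z_i$. But a cyclic module over a local ring is indecomposable.

(3) Suppose that $C$ has higher homology. Let $\kp$ be minimal in the support of $\bigoplus_{k>0}H_k(C)$, and let $k$ be maximal with $H_k(C)_\kp\ne0$. Then $H^{-k}_\kp(C_\kp)=H_k(C)_\kp$. This contradicts \eqref{eq:depth}, since $\dim A/\kp\le\delta$. So $C$ resolves $A$, and \eqref{eq:depth} at the maximal ideal shows that $A$ is Cohen--Macaulay. Since $\Ext^{i}_P(C_k,P)=0$ for $i>0$, the canonical module $\Ext^e_P(A,P)$ is a quotient of $\Hom_P(C_e,P)\cong P$. It is cyclic, so $A$ is Gorenstein.
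\end{proof}

\subsection{Covariants of matrices}\label{sec:cov}
Fix $n\ge2$. Let $\bG=\mathrm{PGL}_{2,\cO}$ act by conjugation on $\kg=M_2(\cO)$ and on the affine space $X$ of $n$-tuples $(x_1,\dots,x_n)$ of $2\times2$ matrices. Put
\[
S=\cO[X],\qquad P=S^{\bG},\qquad E_j=(S\otimes\kg^{\otimes j})^{\bG},\qquad E=E_1\subset M_2(S).
\]
By Donkin \cite{Don92}, $P$ is a finitely generated $\cO$-algebra, generated by the traces and determinants of words in the $x_i$. The module $E$ is spanned over $P$ by these words, and
\begin{equation}\label{eq:acyclic}
H^i(\bG,S\otimes\kg^{\otimes j})=0\qquad(i>0).
\end{equation}
The last two facts follow from his results on invariants and good filtrations for $n+j$ matrices, by taking the part which is multilinear in the last $j$ matrices. By the Cayley--Hamilton identity, words with strictly increasing indices already span $E$. So $E$ is finite over $P$.

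In characteristic zero, results of the next type are due to Van den Bergh \cite{VdB91}. An analogue for vectors in positive characteristic is \cite[Proposition A.1]{RSV19}. Our proof uses the Brauer--Severi scheme of \cite{VdB88}.

\begin{prop}\label{prop:MCM}
The ring $P$ is Gorenstein of relative dimension $4n-3$ over $\cO$. For $0\le j\le n-2$, the $P$-module $E_j$ is maximal Cohen--Macaulay.
\end{prop}

\begin{proof}
Let $B\subset\bG$ be the upper triangular subgroup, $U$ its unipotent radical, and $\alpha$ the weight of the diagonal torus on $\operatorname{Lie}U$. Let $c_i$ be the lower left entry of $x_i$, and let $X^\circ$ be the complement of $V(c_1,\dots,c_n)$. Where $c_i$ is invertible, a unique element of $B$ conjugates $x_i$ into companion form. Hence $X^\circ$ is a $B$-torsor over a smooth $\cO$-scheme $Y$ of relative dimension $4n-2$.

The scheme $Y$ classifies locally free modules of rank two with $n$ endomorphisms and a cyclic vector. The map $Y\to\Spec P$ is proper by the valuative criterion. Indeed, consider a point over a discretely valued field whose invariants are integral. As $E$ is finite over $P$, the translates of the cyclic vector by words span a lattice, and this lattice is the unique extension of the point.

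Let $W$ be a $B$-module, finite free over $\cO$, with all weights at most $(n-1)\alpha$. Let $\mathcal W$ be the associated bundle on $Y$. We claim that
\begin{equation}\label{eq:window}
R\Gamma(Y,\mathcal W)=R\Gamma(B,S\otimes W).
\end{equation}
The cone of $S\to R\Gamma(X^\circ,\cO_X)$ is a shift of $M=H^n_{(c_1,\dots,c_n)}(S)$. This module is spanned by monomials in which every $c_i$ has a negative exponent. The function $c_i$ has weight $\alpha$, and the other coordinates have weight $0$ or $-\alpha$. So all weights of $M\otimes W$ are negative. The weights of $\cO[U]$ are non-positive, so the Hochschild complex of $U$ with coefficients in $M\otimes W$ has no torus invariants. Thus $R\Gamma(B,M\otimes W)=0$, which proves \eqref{eq:window}.

The canonical bundle $\omega_{Y/\cO}$ is associated with $\det\operatorname{Lie}B=\alpha$. The cohomology of $\PP^1$ gives $R\Ind_B^{\bG}\cO=\cO$ and $R\Ind_B^{\bG}\alpha=\cO[-1]$. Take $W=\kg^{\otimes j}$ with $j\le n-2$. It is self-dual, and \eqref{eq:window} applies to both $W$ and $W\otimes\alpha$. With \eqref{eq:acyclic} we obtain
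\[
R\Gamma(Y,\mathcal W)=E_j,\qquad R\Gamma(Y,\mathcal W^\vee\otimes\omega_{Y/\cO})=E_j[-1].
\]
So $E_j$ is finite over $P$, and Grothendieck duality gives
\[
R\Hom_P(E_j,\omega^\bullet_{P/\cO})\cong E_j[4n-3].
\]
The case $j=0$ says that $\omega^\bullet_{P/\cO}\cong P[4n-3]$, which is the first assertion. The general case then says that $\Ext^i_P(E_j,P)=0$ for $i>0$, which is the second.
\end{proof}

For a ring $A$ and $y\in M_2(A)$, put $y^*=\tr y-y$, so that $yy^*=\det y$. Define a sequence $L(y)$, in homological degrees $4,\dots,0$, by
\[
A\xrightarrow{\partial_4}M_2(A)\oplus A\xrightarrow{\partial_3}M_2(A)^{2}\xrightarrow{\partial_2}M_2(A)\oplus A\xrightarrow{\partial_1}A,
\]
\begin{align*}
\partial_4(1)&=(y^*,\det y),&\partial_3(w,b)&=(yw-b,\ wy-b),\\
\partial_2(u,v)&=(uy-yv,\ \tr u-\tr v),&\partial_1(w,a)&=\tr(y^*w)-a\det y.
\end{align*}
We use $L(y)$ in place of the Koszul complex on the entries of $y$, because \eqref{eq:acyclic} does not cover $\bigwedge^2\kg$ when $p=2$.

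\begin{lem}\label{lem:GN}
The sequence $L(y)$ is a complex, compatible with conjugation. If the entries of $y$ generate the unit ideal, it is split exact.
\end{lem}

\begin{proof}
The first assertion is a direct check. For the second we may assume that $A$ is a field and $y\ne0$. The terms have dimensions $1,5,8,5,1$, and $\partial_1,\partial_4$ are non-zero. It remains to see that $\partial_2$ and $\partial_3$ have rank at least $4$. This is clear if $y$ is invertible. Suppose that $y$ has rank one. The matrices $uy-yv$ form a space of dimension $3$, and there is $u$ with $uy=0$ and $\tr u=1$. So $\partial_2$ has rank $4$. If $\partial_3(w,b)=0$, then $b=0$ and $yw=wy=0$, which leaves a line. So $\partial_3$ has rank $4$.
\end{proof}

\subsection{Global deformation rings}\label{sec:global}
Let $\cF_n$ be the free profinite group on $n$ generators, with a representation $\bar\rho:\cF_n\to\GL_2(\F)$. The images of the generators define a maximal ideal of $P$. We denote completion at this ideal by a hat.

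The ring $P$ represents two-dimensional determinants on the free algebra in $n$ variables \cite[Theorem 1.15]{Che14}. For a deformation to a finite ring, the Cayley--Hamilton quotient is finite and the generators are units in it. It follows that $\widehat P$ is the universal pseudo-deformation ring of $\bar\rho$ on $\cF_n$. The universal pair $(t,d)$ is the trace and determinant of the tautological homomorphism $\cF_n\to\widehat E^\times$.

Now let $F$ and $\bar\rho$ be as in Theorem \ref{thm:structure}, and put $G=G_{F,\Sigma}$ and $r_1=[F:\Q]$. Let $\Pi$ be the quotient of $G$ obtained by replacing $\ker\bar\rho$ with its maximal pro-$p$ quotient. It is topologically finitely generated. Every pseudo-deformation of $\bar\rho$ factors through $\Pi$, since the image of $\ker\bar\rho$ modulo its kernel is pro-$p$ \cite[Lemma 3.8]{Che14}.

Choose generators $\gamma_1,\dots,\gamma_n$ of $\Pi$, with $n\ge r_1+1$, such that $\gamma_1,\dots,\gamma_{r_1}$ are complex conjugations at the real places. Let $\Gamma$ be the quotient of $\cF_n$ by the squares of the first $r_1$ generators, and let $\Gamma_0$ be the kernel of $\Gamma\to\Pi$. Put $m=n-1-r_1$, so that $m\le n-2$.

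\begin{lem}\label{lem:relations}
The $\F_p[[\Pi]]$-module $\Gamma_0^{\mathrm{ab}}/p$ is generated by $m$ elements.
\end{lem}

\begin{proof}
By Nakayama's lemma, it suffices to show that $\dim H^1(\Gamma_0,M)^\Pi\le m\dim M$ for every simple $\F_p[[\Pi]]$-module $M$. The kernel of $G\to\Pi$ has no non-trivial $p$-quotient. So $H^1(\Pi,M)=H^1(G,M)$ and $H^2(\Pi,M)\subset H^2(G,M)$. A class in $H^2(\Pi,M)$ which dies on $\Gamma$ is trivial at the real places, and $H^2(G,M)\to\bigoplus_{v|\infty}H^2(G_v,M)$ is surjective \cite[I, Corollary 4.16]{Mil06}. The inflation-restriction sequence therefore gives
\[
\dim H^1(\Gamma_0,M)^\Pi\le h^1(\Gamma,M)-h^1(G,M)+h^2(G,M)-\sum_{v|\infty}h^2(G_v,M).
\]
Counting cocycles on the free product $\Gamma$, and applying Tate's Euler characteristic formula to $G$, we find
\begin{align*}
h^1(\Gamma,M)&=(n-1)\dim M+h^0(G,M)+\sum_{v|\infty}\bigl(h^1(G_v,M)-h^0(G_v,M)\bigr),\\
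h^2(G,M)-h^1(G,M)&=-r_1\dim M-h^0(G,M)+\sum_{v|\infty}h^0(G_v,M).
\end{align*}
Since $G_v$ is cyclic, $h^1(G_v,M)=h^2(G_v,M)$. The bound is thus $m\dim M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
Lift the generators in Lemma \ref{lem:relations} to $w_1,\dots,w_m\in\cF_n$, and put $y_i=w_i-1\in\widehat E$. Let $J\subset\widehat P$ be generated by
\[
t(\gamma_v),\quad d(\gamma_v)+1\quad(1\le v\le r_1),\qquad \tr(y_i\widehat E),\quad\det y_i\quad(1\le i\le m).
\]
We claim that $R_F=\widehat P/J$. We have $t(w_ih)-t(h)=\tr(y_ih)$ and $d(w_i)=1+\tr y_i+\det y_i$, and $\widehat E$ is spanned by group elements. So the second set of equations says exactly that the $w_i$ lie in the kernel of $(t,d)$. In particular $J$ vanishes in $R_F$. Conversely, modulo $J$ the kernel also contains $\gamma_v^2$ for $v\le r_1$, so $(t,d)$ factors through $\Gamma$. The image of $\Gamma_0$ modulo the kernel is a pro-$p$ group with trivial Frattini quotient. It is therefore trivial, and $(t,d)$ is an odd pseudo-representation of $\Pi$. This proves the claim.

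Form the complexes $L(y_i)$ over $S\otimes_P\widehat P$, and put
\[
C=\bigl(L(y_1)\otimes\dots\otimes L(y_m)\bigr)^{\bG}\otimes_{\widehat P}\operatorname{Kos},
\]
where $\operatorname{Kos}$ is the Koszul complex on the $2r_1$ elements $t(\gamma_v)$ and $d(\gamma_v)+1$. This complex has length $e=4m+2r_1$, and $C_0=C_e=\widehat P$. Its terms are direct sums of modules $\widehat E_j$ with $j\le m\le n-2$. They are maximal Cohen--Macaulay by Proposition \ref{prop:MCM}. Since $\tr(y^*w)=\tr(yw^*)$, we have $H_0(C)=\widehat P/J$.

Let $\kp$ be a prime of $\widehat P$ not containing $J$. Then either $\operatorname{Kos}_\kp$ is split exact, or the entries of some $y_i$ generate the unit ideal of $S\otimes_P\widehat P_\kp$. In the second case, $\bigotimes_iL(y_i)_\kp$ is a bounded exact complex by Lemma \ref{lem:GN}. Its terms are $\bG$-acyclic by \eqref{eq:acyclic} and flat base change. In both cases $C_\kp$ is exact. Now apply Proposition \ref{prop:CA}, noting that
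\[
\dim\widehat P-e=4n-2-4(n-1-r_1)-2r_1=2+2r_1.\qedhere
\]
\end{proof}

\section{Hecke algebras}\label{sec:hecke}

From here until the proof of Corollary \ref{cor:totally-real}, the base field is $\Q$ and $R=R_\Q$.

\subsection{Emerton's setting}\label{sec:emerton}
Let $\T_{\le k}(N)$ be the ring of endomorphisms of $\bigoplus_{i=1}^kM_i(\Gamma_1(N))$ generated by $T_\ell$ and $\ell S_\ell$ for $\ell\nmid Np$, where $\ell S_\ell=\ell^{i-1}\langle\ell\rangle$ in weight $i$. Put $\T(N)=\varprojlim_k\cO\otimes\T_{\le k}(N)$. A \emph{modular point} is a point defined by a classical eigenform of level $N$. The ring $\T(N)$ embeds in the product of the residue fields of its modular points. So it is reduced and $\cO$-flat, and modular points are dense in it.

We use the following facts from \cite[Section 2]{Eme11a}. The ring $\T(N)$ is a finite product of CNL rings. It carries an odd pseudo-representation whose trace and determinant at an arithmetic Frobenius are $T_\ell$ and $\ell S_\ell$. The set of representations attached to its $\overline\Q_p$-points is stable under Tate twists. Finally, by the infinite fern, all its components have dimension at least $4$ \cite[Corollary 2.28]{Eme11a}.

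Let $\T=\T(N)_{\bar\rho}$ be the factor with residual representation $\bar\rho$, or zero if there is none. We regard $\Spec\T$ as a closed subscheme of $\Spec R$. Swan conductors are preserved by reduction, so every characteristic zero point of $R$ has prime-to-$p$ conductor dividing $N$.

\begin{lem}\label{lem:small}
The one-dimensional primes $x$ of $R$ for which $\rho_x$ is reducible, or induced from a quadratic field, lie in a closed subset of dimension at most $3$ whose special fibre has dimension at most $2$.
\end{lem}

\begin{proof}
Only finitely many quadratic fields and residual characters can occur. The deformation ring of a character of a quadratic field, or of a pair of characters of $\Q$, is the completed group ring of an abelian pro-$p$ group of rank at most $2$. It is finite over $R$, since the character values are roots of the polynomials $X^2-t(g)X+d(g)$. Take the union of the images of these spectra.
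\end{proof}

\begin{lem}\label{lem:regular}
Let $x$ be a closed point of $\Spec R[1/p]$. Assume one of the following.
\begin{enumerate}
\item $\rho_x$ is a Tate twist of the representation of a cuspidal newform of weight at least $2$ and level prime to $p$.
\item $\rho_x=\chi_1\oplus\chi_2$, with $H^2(G_{\Q,\Sigma},(\chi_1/\chi_2)^{\pm1})=0$.
\end{enumerate}
Then $R_x$ is regular of dimension $3$.
\end{lem}

\begin{proof}
By Theorem \ref{thm:structure}(1), $\dim R_x\ge3$. It suffices to bound the dimension of the tangent space by $3$.

(1) This is the argument of \cite[Theorem 8.2]{Kis04}. Put $W=\ad\rho_x$. Since the level is prime to $p$, the form does not have CM by a subfield of $\Q(\mu_{p^\infty})$. Hence $H^1_f(\Q,W)=0$ by \cite[Theorem 5.4]{NT23}. The local components of a cusp form are generic, so $H^2(G_v,W)=0$ for all $v\in\Sigma$. Thus $H^1(G_v,W)/H^1_f(G_v,W)$ vanishes for $v\ne p$, and has dimension $3$ for $v=p$ because the Hodge--Tate weights are distinct. The tangent space $H^1(G_{\Q,\Sigma},W)$ embeds in this last space.

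(2) The character $\eta=\chi_1/\chi_2$ is odd, so the Euler characteristic formula gives $h^1(\eta)=h^1(\eta^{-1})=1$. By Bella\"iche's description of the tangent space \cite{Bel12}, its dimension is at most $2h^1(\mathbf 1)+h^1(\eta)h^1(\eta^{-1})=3$.
\end{proof}

The dimension statement in the next proposition is due to \cite{Zha25} for odd $p$ and to \cite{OAI26b} for $p=2$.

\begin{prop}\label{prop:T-components}
Every irreducible component of $\Spec\T$ has dimension $4$ and is an irreducible component of $\Spec R$. The ring $R$ is reduced at its generic point.
\end{prop}

\begin{proof}
The component has dimension at least $4$, and there are only finitely many modular points of weight one. By Lemma \ref{lem:small}, it contains a cuspidal modular point $x$ of weight at least $2$. By Lemma \ref{lem:regular}, $R_x$ is a domain of dimension $3$. All assertions follow.
\end{proof}

\subsection{Diamond operators at $p=2$}\label{sec:diamond}
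Let $p=2$ and let $M$ be odd. Define $\mathbf h(M)$ in the same way as $\T(M)$, but using only cusp forms and including the operators $U_\ell$ for $\ell|M$. For any lift $\varphi_\ell\in G_\ell$ of arithmetic Frobenius, newform theory and local-global compatibility give
\begin{equation}\label{eq:U}
U_\ell^{v_\ell(M)}\bigl(U_\ell^2-t(\varphi_\ell)U_\ell+d(\varphi_\ell)\bigr)=0.
\end{equation}
If $v_\ell(M)=1$, the first factor can be omitted. In particular $\mathbf h(M)$ is finite over $\T(M)$.

Let $\Delta_M$ be the $2$-Sylow subgroup of $(\Z/M)^\times$. It maps to $\mathbf h(M)^\times$ by diamond operators, which are values of $d$ on the inertia groups at the primes dividing $M$.

\begin{prop}\label{prop:flat}
If $M=1$ or $M\ge5$, then $\mathbf h(M)$ is flat over $\cO[\Delta_M]$.
\end{prop}

\begin{proof}
The case $M=1$ is clear. Otherwise, let $\mathbf V$ be Katz's space of cuspidal $2$-adic modular functions of level $\Gamma_1(M)$ over $\cO$. These are the functions on the Igusa tower which vanish at the cusps. Classical cusp forms of level $M$ span a dense subspace of $\mathbf V[1/2]$ (cf.\ \cite{Kat75}). We recall why this holds at $p=2$. The Igusa tower is a $\Z_2^\times$-torsor over the ordinary locus, which is affine. By Mahler's theorem, the sections of the bundles $\omega^k(-\mathrm{cusps})$ over that locus span a dense subspace. Each such section is a limit of classical forms, because $E_4$ lifts a power of the Hasse invariant and $E_4^{2^i}\to1$.

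Thus $\mathbf h(M)$ acts on $\mathbf V$. The operator $U_2$ has the right inverse $q\mapsto q^2$, so $\mathbf V_0=\ker U_2$ is a Hecke direct summand. Consider the map $T\mapsto a_1\circ T$ from $\mathbf h(M)$ to the Pontryagin dual of $\mathbf V_0\otimes K/\cO$. It is surjective by the $q$-expansion principle. It is injective because a non-zero cusp form of odd level has a non-zero coefficient of odd index. As $\mathbf h(M)$ is $\cO$-flat, it suffices to prove that $\mathbf V/\varpi$ is an injective $\F[\Delta_M]$-module.

This module is the direct limit of the spaces of sections of $\cO(-\mathrm{cusps})$ on the affine Igusa curves of level $2^i$, $i\ge2$. The group $\Delta_M$ acts freely on these curves. Indeed, ordinary elliptic curves and Tate curves have only the automorphisms $\pm1$, and $-1$ moves the Igusa structure. Moreover, the monodromy at a cusp fixes the Igusa structure and has odd order on the $M$-torsion. By \'etale descent each space of sections is cohomologically trivial, hence injective over $\F[\Delta_M]$. The same holds for the limit.
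\end{proof}

\section{Zariski density of modular points: the case $p>2$}\label{sec:odd}

In this section $p$ is odd. Let $\chi:G_{\Q,\Sigma}\to\cO^\times$ be a lift of $\det\bar\rho$ which is crystalline at $p$. Write $R^\chi$ and $R_p$ for the pseudo-deformation rings of $\bar\rho$ and $\bar\rho|_{G_{\Q_p}}$ with determinant $\chi$, and put $\Lambda=\cO[[1+p\Z_p]]$.

\subsection{Finiteness and modularity}
We use the following known results. Where they were proved for a particular de Rham determinant, the general case follows by twisting.

\begin{thm}\label{thm:inputs}\leavevmode
\begin{enumerate}
\item Every irreducible component of $\Spec R^\chi$ has dimension $3$ and characteristic zero.
\item The map $R_p\to R^\chi$ is finite.
\item Let $A$ be a domain quotient of $R^\chi$, with generic point $x$. Suppose that $G_{\Q_p}$ acts on a line in $\rho_x$ by a character $\psi$. Then the $A$-algebra $A[\psi]$ generated by the values of $\psi$ is finite over $\Lambda$, which acts through $\psi\circ\rec_p$.
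\item Suppose that $\bar\rho|_{G_{\Q_p}}$ is absolutely irreducible. Let $I\subset R_p$ define the closure of the potentially crystalline points of a fixed inertial type and fixed distinct Hodge--Tate weights. Then $R^\chi/IR^\chi$ is finite over $\cO$.
\item Every continuous, odd, irreducible $\rho:G_{\Q,\Sigma}\to\GL_2(\overline\Q_p)$ which is de Rham at $p$ with distinct Hodge--Tate weights is a Tate twist of the representation of a cuspidal newform.
\end{enumerate}
\end{thm}

\begin{proof}
For (1), see \cite[Theorems 1.2.6 and 1.2.7]{Zha25} and their proofs. Part (2) is \cite[Theorem 1.2.9]{Zha25}. Part (3) is \cite[Theorems 5.1.1 and 6.1.1]{Pan22a} if $\bar\rho$ is reducible, and \cite[Theorem A.3.1]{Zha25} otherwise. Part (4) is \cite[Theorem A.4.3]{Zha25}. Part (5) is \cite[Theorem 1.0.2]{Zha24}, which completes work of Skinner--Wiles, Kisin, Emerton, Pa\v sk\=unas, Hu--Tan, Tung and Pan.
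\end{proof}

\subsection{Pa\v sk\=unas theory and crystalline points}
Put $\cK=\GL_2(\Z_p)$ and $\zeta=(\chi\varepsilon^{-1})\circ\rec_p$, so that $\zeta(z)=z^k$ on $\Z_p^\times$ for some integer $k$. Consider the block attached to $\bar\rho|_{G_{\Q_p}}$ in the category dual to the locally finite smooth representations of $\GL_2(\Q_p)$ with central character $\zeta$. Let $\mathbf P$ be its projective generator and $\mathcal E=\End\mathbf P$. The block is equivalent to the category of compact right $\mathcal E$-modules. For an object $M$, put $\Pi(M)=\Hom^{\mathrm{cont}}_\cO(M,K)$. For a closed point $x$ of $\Spec R_p[1/p]$, with prime $\kp_x\subset R_p$, put $\Pi_x=\Pi(\mathbf P/\kp_x\mathbf P)$. We need three facts.

\begin{enumerate}
\item[(P1)] The ring $R_p$ maps to the centre of $\mathcal E$, and $\mathcal E$ is a finite $R_p$-module with full support \cite[Theorems 1.3 and 1.4]{PT21}. For the support we also use that $R_p$ is $\cO$-flat \cite[Corollary 5.11]{BIP23}.
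\item[(P2)] The module $\mathbf P$ is projective among compact $\cO[[\cK]]$-modules with its central character \cite[Corollary 5.3]{Pas15}.
\item[(P3)] The Banach representation $\Pi_x$ has finite length. If $\rho_x$ is irreducible, all its constituents are infinite-dimensional. Let $\Theta=\Sym^b\cO^2\otimes\det^a\otimes(\nu\circ\det)$ with $\nu^2=1$. If $\Hom_\cK(\Theta,\Pi_x)\ne0$, then the twist of $\rho_x$ by $\nu$ is crystalline. Its Hodge--Tate weights depend only on $(a,b)$ and differ by $b+1$.
\end{enumerate}
For (P3), the constituents of $\Pi_x$ are determined in \cite[Section 6]{PT21}. If $\rho_x$ is irreducible, they correspond to $\rho_x$ under the $p$-adic Langlands correspondence, and \cite[Theorem 1.3]{CDP14} applies. If $\rho_x=\psi_1\oplus\psi_2$, they are constituents of the unitary principal series induced from $\psi_1\otimes\psi_2\varepsilon^{-1}$ and $\psi_2\otimes\psi_1\varepsilon^{-1}$. The type $\Theta$ then determines the $\psi_i|_{\Z_p^\times}$ up to order.

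\begin{prop}\label{prop:crystalline}
Let $C$ be an irreducible component of $\Spec R^\chi$. Then $C[1/p]$ has closed points $y$ for which $(\rho_y|_{G_{\Q_p}})^{\mathrm{ss}}$ is crystalline, with arbitrarily large difference of Hodge--Tate weights.
\end{prop}

\begin{proof}
By Theorem \ref{thm:inputs}(1) and (2), the image of $C$ in $\Spec R_p$ is $V(\kp)$ for a three-dimensional prime $\kp$ of characteristic zero.

\textit{Step 1. The module $\mathbf P/\kp\mathbf P$ is finitely generated over $\cO[[\cK]]$.}

Every irreducible smooth $\F$-representation of $\cK$ with central character $\bar\zeta$ is the reduction of some $\Theta$ as in (P3), with $0\le b\le p-1$ and $b+2a=k$. Put $M(\Theta)=\mathbf P\otimes_{\cO[[\cK]]}\Theta$. By Nakayama's lemma, we must show that $M(\Theta)/(\varpi,\kp)$ is finite.

By (P1), the closed fibre of $\mathbf P$ over $R_p$ has finite length, so it is dual to an admissible representation. Hence $M(\Theta)$ is finite over $R_p$. It is $\cO$-flat by (P2). Its support is therefore the closure of the points $x$ with $\Hom_\cK(\Theta,\Pi_x)\ne0$. If $M(\Theta)/(\varpi,\kp)$ were infinite, there would be a positive-dimensional domain quotient $A$ of $R^\chi/\varpi$ lying over this support.

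If $\bar\rho|_{G_{\Q_p}}$ is absolutely irreducible, this contradicts (P3) and Theorem \ref{thm:inputs}(4). Otherwise all these $\rho_x$ are reducible. Indeed, an irreducible crystalline representation with distinct weights differing by at most $p$ has irreducible reduction \cite[Th\'eor\`eme 3.2.1]{Ber10}. By (P3), these $\rho_x$ all have the same restriction to inertia. So the local pseudo-representation over $A$ is reducible and constant on inertia. The character $\psi$ in Theorem \ref{thm:inputs}(3) is then trivial on $1+p\Z_p$. Thus $A$ is finite over $\F$, a contradiction.

\textit{Step 2. This module has positive rank.}

Let $\cK_1$ be a sufficiently deep principal congruence subgroup of $\mathrm{SL}_2(\Z_p)$. The graded ring of $\Z_p[[\cK_1]]$ is a polynomial ring in four variables over $\F_p$. This gives a dimension for finitely generated modules, equal to $4$ exactly for those of positive rank \cite{Ven02}. By additivity of multiplicities, the cokernel of an injective endomorphism of a non-zero module has strictly smaller dimension. By Step 1, this theory applies to all quotients of $\mathbf P/\kp\mathbf P$.

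By Theorem \ref{thm:inputs}(3), the locally reducible locus of $C$ has dimension at most $2$. So there is a chain $\kp=\kp_0\subsetneq\kp_1\subsetneq\kp_2=\kp_x$ with $x$ of characteristic zero and $\rho_x$ irreducible. Put $\mathrm m_{-1}=\mathcal E$. For $i=0,1,2$, let $\mathrm m_i$ be the largest quotient of $\mathrm m_{i-1}/\kp_i$ which is torsion free over $R_p/\kp_i$. By (P1) and Nakayama's lemma, $\mathrm m_i$ is an $\mathcal E$-module with support $V(\kp_i)$. Let $M_i$ be the corresponding quotient of $\mathbf P/\kp_i\mathbf P$.

For $i=0,1$, an element of $\kp_{i+1}\setminus\kp_i$ is injective on $M_i$ and kills its quotient $M_{i+1}$. Hence $\dim M_0>\dim M_1>\dim M_2$. The object $M_2$ is non-zero and $\cO$-torsion free, and $\Pi(M_2)\subset\Pi_x$ is infinite-dimensional by (P3). So $M_2/\varpi$ is infinite, and $\dim M_2\ge2$. It follows that $\dim M_0=4$.

\textit{Step 3. Algebraic vectors.}

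By Step 2 there is a non-zero $\cO[[\cK_1]]$-linear map $M_0\to\cO[[\cK_1]]$. Its image has infinite $\cO$-rank. By duality and Frobenius reciprocity, we obtain a continuous $\cK$-map $\mathcal C_\zeta(\cK)\to\Pi(M_0)$ with infinite-dimensional image. Here $\mathcal C_\zeta(\cK)$ is the space of continuous $K$-valued functions on $\cK$ with central character $z^k$.

The algebraic functions are dense in $\mathcal C_\zeta(\cK)$. They form a direct sum, with finite multiplicities, of the representations $\Sym^b\otimes\det^a$ with $b+2a=k$. Hence $\Hom_\cK(\Sym^b\otimes\det^a,\Pi(M_0))\ne0$ for infinitely many $b$. By Step 1 this space is finite-dimensional. It therefore contains a non-zero vector killed by some $\kp_x\supset\kp$. Apply (P3) and lift $x$ to $C$.
\end{proof}

\subsection{Pro-modularity}

\begin{thm}\label{thm:odd}
For odd $p$, every irreducible component of $\Spec R$ lies in $\Spec\T$.
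\end{thm}

\begin{proof}
Let $G^{\mathrm{ab}}(p)$ be the maximal abelian pro-$p$ quotient of $G_{\Q,\Sigma}$. Twisting gives $R\cong R^\chi\widehat\otimes_\cO\cO[[G^{\mathrm{ab}}(p)]]$. After enlarging $\cO$, each component of the second factor is a formal disc containing a finite order character unramified at $p$. So a given component of $\Spec R$ contains a component $C$ of $\Spec R^\chi$, for a suitable crystalline $\chi$.

It suffices to find a point of $C\cap\Spec\T$ to which Lemma \ref{lem:regular} applies. Only one component of $\Spec R$ passes through such a point, and by Proposition \ref{prop:T-components} it is a component of $\Spec\T$. By Theorem \ref{thm:inputs}(5) and local-global compatibility, any irreducible point which is crystalline with distinct weights will do.

Take a sequence of points $y$ from Proposition \ref{prop:crystalline} whose weight differences are positive and tend to infinity. One of the following cases occurs.

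\textbf{Case 1}: some $\rho_y|_{G_{\Q_p}}$ is irreducible. Then $y$ is the required point.

\textbf{Case 2}: infinitely many $\rho_y$ are reducible. They have the form $\psi_1\varepsilon^a\oplus\psi_2\varepsilon^b$, where the $\psi_i$ belong to a finite set of finite order characters unramified at $p$. For large $|a-b|$ these are Tate twists of Eisenstein series of level $N$, so they lie in $\Spec\T$. For $\psi$ of finite order, $H^2(G_{\Q,\Sigma},\psi\varepsilon^i)=0$ for all but finitely many $i$, by the weak Leopoldt theorem for cyclotomic $\Z_p$-extensions. So Lemma \ref{lem:regular}(2) applies to almost all of these points.

\textbf{Case 3}: infinitely many $\rho_y$ are irreducible but reducible on $G_{\Q_p}$. Their closure has a component $\Spec A$ of dimension at least $2$. Its generic representation is irreducible, and has a $G_{\Q_p}$-stable line with some character $\psi$. By Theorem \ref{thm:inputs}(3), $\Lambda\to A[\psi]$ is finite. So $\dim A=2$ and this map is injective.

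For each large $a$ with $\bar\psi|_{I_p}=\omega^a$, choose a characteristic zero point of $A[\psi]$ at which $\psi|_{I_p}=\varepsilon^a$. All but finitely many of these points are globally irreducible. At such a point $\psi$ is still the character of a stable line, because the identities
\[
t\bigl(g(\sigma-\psi(\sigma))(\tau-\chi\psi^{-1}(\tau))\bigr)=0\qquad(g\in G_{\Q,\Sigma},\ \sigma,\tau\in G_{\Q_p})
\]
specialize. For large $a$, every extension of $\chi\psi^{-1}$ by $\psi$ is crystalline with distinct weights. This gives the required point.
\end{proof}

\section{Zariski density of modular points: the case $p=2$}\label{sec:two}

In this section $p=2$.

\subsection{Components of characteristic zero}

\begin{thm}[{\cite[Theorem 1.1]{OAI26a}}]\label{thm:openai}
Every continuous, odd, irreducible, finitely ramified representation $G_\Q\to\GL_2(\overline\Q_2)$ is attached to a point of $\T(N')$ for some odd $N'$.
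\end{thm}

\begin{prop}\label{prop:horizontal}
The space $\Spec R$ has a component of characteristic zero, and $\Spec\T$ is the union of all such components.
\end{prop}

\begin{proof}
If $\bar\rho$ is absolutely irreducible, Serre's conjecture \cite{KW09,Kis09} gives a modular lift unramified outside $\Sigma$. If $\bar\rho=\bar\chi_1\oplus\bar\chi_2$, then $\chi_1\oplus\chi_2\varepsilon$ is an odd lift, where the $\chi_i$ are Teichm\"uller lifts. So $R[1/2]\ne0$.

Let $C$ be a component of characteristic zero. By Theorem \ref{thm:openai}, the closed points of $C[1/2]$ are covered by countably many closed subsets. These are the reducible locus and the sets $C\cap\Spec\T(N')_{\bar\rho}$, for odd multiples $N'$ of $N$; the intersection is formed after enlarging $\Sigma$. One of these subsets is all of $C$. To see this, write $C$ as a finite cover of $\Spec\cO[[x_1,\dots,x_i]]$. A proper closed subset maps into the zero set of a non-zero power series, and by Baire's theorem countably many such sets cannot cover $(\varpi\cO)^i$.

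By Theorem \ref{thm:structure}(1), $\dim C\ge4$. So Lemma \ref{lem:small} excludes the reducible locus. By Proposition \ref{prop:T-components} at level $N'$, $C$ is a component of some $\Spec\T(N')_{\bar\rho}$. Cusp forms of level $N'$ are therefore dense in $C$. Their conductors divide $N$, so $C\subset\Spec\T$. The reverse inclusion follows from the $\cO$-flatness of $\T$.
\end{proof}

\subsection{A point with large image}\label{sec:setup}
The rest of this section proves the following result.

\begin{thm}\label{thm:vertical}
The space $\Spec R$ has no irreducible component of characteristic $2$.
\end{thm}

Suppose otherwise. Among all counterexamples $(\cO,\Sigma,\bar\rho)$, choose one with $|\Sigma|$ minimal. Since $\F^\times$ has odd order, we may twist so that $\det\bar\rho=1$. Put $H=\ker\varepsilon\subset G_{\Q,\Sigma}$.

\begin{lem}\label{lem:point}
There are a minimal prime $\kc$ of $R$ containing $\varpi$ and a one-dimensional prime $\kq\supset\kc$ in $\Spec\T$ with the following properties.
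\begin{enumerate}
\item $\rho_\kc$ is ramified at every odd prime in $\Sigma$.
\item $\rho_\kq$ is irreducible on every open subgroup of $H$.
\end{enumerate}
\end{lem}

\begin{proof}
Apply Theorem \ref{thm:structure}(2), dividing the components according to their characteristic. By Proposition \ref{prop:horizontal}, some component $V(\kc)$ of characteristic $2$ meets $\Spec\T$ in a set $Z$ of dimension at least $3$. By minimality of $\Sigma$ and Proposition \ref{prop:T-components}, the special fibre for any smaller ramification set has dimension $3$. As $\dim R/\kc\ge4$, this proves (1).

In the special fibre, consider the closed locus where all the functions $t(g)^2/d(g)$ equal their residual values. It is finite over the special fibre of the deformation ring of $\det\bar\rho$, so it has dimension at most $1$. Choose a one-dimensional prime $\kq\in Z$ outside this locus and outside the set of Lemma \ref{lem:small}. Then $\rho_\kq$ is irreducible, not induced, and of infinite projective image. Hence its image is not virtually solvable. Since $G_{\Q,\Sigma}/H$ is abelian, (2) follows.
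\end{proof}

After enlarging $\cO$, choose a lattice
\[
\rho:G_{\Q,\Sigma}\to\GL_2(\F[[z]])
\]
in $\rho_\kq$, and put $\kappa=\F((z))$. The reduction $\rho_0$ of $\rho$ has semisimplification $\bar\rho$. We assume that $\cO$ contains the $(\ell^2-1)$-th roots of unity for all odd $\ell\in\Sigma$. Fix a character $\xi:\Delta_N\to\cO^\times$ which is faithful on each cyclic factor $\Delta_\ell$.

\subsection{Local deformation rings}\label{sec:local}
Put $\mathcal S=\Sigma\cup\{\infty\}$ and $s=|\mathcal S|$. For $v\in\mathcal S$, let $R_v^\square$ be the framed deformation ring of $\rho_0|_{G_v}$, with oddness imposed at the real place. Let $R^\loc$ be their completed tensor product. We describe the factors.

At the real place, $R^\square_v$ is a completed local ring of the quadric $Y_\infty$ of matrices with trace $0$ and determinant $-1$. This quadric is flat of relative dimension $2$, with smooth generic fibre and reduced special fibre.

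At $2$, the ring is flat of relative dimension $8$ and has two components $R_2^\pm$, given by the sign of $\det(\rec_2(-1))$. The rings $R_2^\pm$ and $R_2^\pm/\varpi$ are normal domains \cite[Theorems 1.1 and 1.2]{BIP23}.

For odd $\ell\in\Sigma$, let $I'_\ell$ be the kernel of the projection of $I_\ell$ onto its maximal pro-$2$ quotient. Let $\Sigma_1$ be the set of odd $\ell\in\Sigma$ with $\rho_0(I'_\ell)=1$. If $\ell\notin\Sigma_1$, then $\rho_0|_{I'_\ell}$ is a sum of two distinct characters, as $\det\rho_0=1$. The lifts are then sums of two characters, or induced from a fixed quadratic extension. So $R_\ell^\square$ is a power series ring in four variables over the group ring of a finite abelian $2$-group.

If $\ell\in\Sigma_1$, a lift is a pair $(\Phi_\ell,\Psi_\ell)$ with $\Phi_\ell\Psi_\ell\Phi_\ell^{-1}=\Psi_\ell^\ell$. Here $\Psi_\ell$ is the image of a generator of $I_\ell/I'_\ell$. Its eigenvalues are roots of unity of $2$-power order. In characteristic $2$, $\Psi_\ell$ is therefore unipotent and commutes with $\Phi_\ell$. Such pairs form a space of dimension $4$. Altogether,
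\begin{equation}\label{eq:dimloc}
\dim R^\loc/\varpi\le4s+2.
\end{equation}

\begin{lem}\label{lem:ihara}
Let $R^\loc\to\cA$ be a regular homomorphism to a noetherian local ring of residue characteristic $2$. Let $\kP_0$ be a minimal prime of $\cA$ with $\varpi\notin\kP_0$, and let $\kc_0$ be a prime with $\varpi\in\kc_0$. For each $\ell\in\Sigma_1$, assume that $\det\Psi_\ell$ has order $|\Delta_\ell|$ modulo $\kP_0$, and that $\Psi_\ell\ne1$ modulo $\kc_0$. Then $\kP_0\subset\kc_0$.
\end{lem}

\begin{proof}
Fix $\ell\in\Sigma_1$, and let $\zeta_1,\zeta_2\in\cO$ be the eigenvalues of $\Psi_\ell$ modulo $\kP_0$. The $\ell$-th power map either fixes or exchanges them. They are distinct: otherwise $\zeta_1^{\ell-1}=1$, and $\det\Psi_\ell=\zeta_1^2$ would have order less than $|\Delta_\ell|$. Let $Y_\ell\subset\GL_2^2$ be the scheme of pairs $(\Phi,\Psi)$ with $\Phi\Psi\Phi^{-1}=\Psi^\ell$, such that $\Psi$ has characteristic polynomial $(X-\zeta_1)(X-\zeta_2)$.

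We construct a proper map $\widetilde Y_\ell\to Y_\ell$. For two lines $L_1,L_2$ in $V=\cO^2$, put $\mathcal L=\Hom(V/L_2,L_1)\subset\End V$ and $\mathcal D=\cO\cdot1\oplus\mathcal L$. These are subbundles over $\PP^1\times\PP^1$. Let $\mathcal D^\perp$ be the orthogonal of $\mathcal D$ for the trace pairing. Let $\widetilde Y_\ell$ classify tuples $(L_1,L_2,\nu,\Phi)$ such that
\begin{itemize}
\item $\nu\in\mathcal L$ and $\tr\nu=\zeta_1-\zeta_2$;
\item $\Phi$ is an invertible element of $\mathcal D$ if the $\zeta_i$ are fixed, and of $\mathcal D^\perp$ if they are exchanged.
\end{itemize}
The trace on $\mathcal L$ vanishes to first order along the diagonal and nowhere else. So $\widetilde Y_\ell$ is locally smooth over the curve $xy=\zeta_1-\zeta_2$. It is flat, with smooth generic fibre and reduced special fibre.

Put $\Psi=\zeta_2+\nu$. In characteristic zero the $L_i$ are the eigenlines of $\Psi$, and $\mathcal D$ and $\mathcal D^\perp$ consist of the diagonal and antidiagonal matrices. By flatness we obtain a proper map $\widetilde Y_\ell\to Y_\ell$, bijective on points of characteristic zero.

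Consider its fibre over a geometric point of characteristic $2$ with $\tr\Phi=0$.
\begin{itemize}
\item If $\Psi\ne1$, then necessarily $L_1=L_2=\ker(\Psi-1)$. Here $\mathcal D=\mathcal D^\perp$ is the centralizer of $\Psi$, so the fibre is one point.
\item If $\Psi=1$ and the $\zeta_i$ are fixed, the fibre is $\PP^1\times\PP^1$ for scalar $\Phi$, and one point otherwise.
\item If $\Psi=1$ and the $\zeta_i$ are exchanged, the fibre is $\{L_2=\Phi L_1\}\cong\PP^1$.
\end{itemize}
All these fibres are non-empty and connected. At $\kc_0$, the matrix $\Phi_\ell$ centralizes a non-trivial unipotent matrix. So $\tr\Phi_\ell$ vanishes at $\kc_0$, and hence at the closed point of $\cA$.

Let $R_1$ be the quotient of $R^\loc$ which imposes these characteristic polynomials at $\Sigma_1$ and selects, at each other finite place, the component containing the image of $\kP_0$. Put $\cA_1=\cA\otimes_{R^\loc}R_1$. Its spectrum contains $\kP_0$ and all points of characteristic $2$. The ring $R_1$ is a power series ring over a completed local ring of the excellent scheme
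\[
Y=\Spec R_2^\pm\times Y_\infty\times\prod_{\ell\in\Sigma_1}Y_\ell.
\]
So $\Spec\cA_1\to Y$ is regular. Define $\widetilde Y$ by replacing each $Y_\ell$ with $\widetilde Y_\ell$. It is flat, with normal generic fibre and reduced special fibre, hence normal.

The base change $\widetilde Y\times_Y\Spec\cA_1$ is therefore normal. It is proper over a local ring and has connected closed fibre, so it is connected, and thus irreducible. Its image is an irreducible closed set containing $\kP_0$ and $\kc_0$. Since $\kP_0$ is minimal, this set is $V(\kP_0)$.
\end{proof}

\subsection{Taylor--Wiles primes}\label{sec:TW}
Let $W=\ad\rho$ be the full adjoint representation over $\F[[z]]$, and put $W_\kappa=W\otimes\kappa$ and $W_k=W/z^k$. As in \cite{KW09}, two scalar classes cannot be removed by Taylor--Wiles primes. We compensate with the Kummer character $\beta:G_{\Q(\mu_8),\Sigma}\to\F_2$ of $\sqrt2$.

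\begin{lem}\label{lem:TW}
There are $\sigma_1,\dots,\sigma_r\in H$, with $\tr\rho(\sigma_i)\ne0$, such that the map
\[
\mathrm{ev}:H^1(G_{\Q,\Sigma},W_\kappa)\oplus\kappa\to\bigoplus_iW_\kappa/(\sigma_i-1),\qquad(\phi,a)\mapsto\bigl(\phi(\sigma_i)+a\beta(\sigma_i)\bigr)_i,
\]
has a two-dimensional kernel.
\end{lem}

\begin{proof}
The elements of non-zero trace are dense in $H$. Indeed, by Lemma \ref{lem:point}(2), the image of every coset of an open subgroup spans $M_2(\kappa)$. Let $\phi$ be a cocycle on $H$ with $\phi(\sigma)\in(\sigma-1)W_\kappa$ for all these elements. Then $\tr(\phi(\sigma)\rho(\sigma))=0$ for them, and by continuity on all of $H$. So the first order deformation of $\rho|_H$ defined by $\phi$ has constant trace. As $\rho|_H$ is absolutely irreducible, Carayol's lemma shows that $\phi$ is a coboundary.

We may thus choose the $\sigma_i$ so that $\ker(\mathrm{ev})$ is the kernel of
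\[
(\phi,a)\mapsto\phi|_H+a\beta\in H^1(H,W_\kappa).
\]
We have $W_\kappa^H=\kappa$. If the scalar class $\beta$ extended to $G_{\Q,\Sigma}$, its transgression in $H^2(\Z_2^\times,\kappa)$ would vanish. Then $\beta$ would extend to a homomorphism $G_{\Q,\Sigma}\to\kappa$, although $2^{1/4}\notin\Q^{\mathrm{ab}}$. Hence $a=0$ on the kernel, and the kernel is $H^1(\Z_2^\times,\kappa)\cong\kappa^2$.
\end{proof}

For $j\ge1$, choose a set $Q_j=\{q_{1,j},\dots,q_{r,j}\}$ of $r$ primes outside $\Sigma$, congruent to $1$ modulo $8$. By Chebotarev's theorem we can arrange that chosen Frobenius elements at $q_{i,j}$ converge to $\sigma_i$ as $j\to\infty$. In particular $q_{i,j}\to1$ in $\Z_2$.

Let $\Pi$ and $\Pi_j$ be the quotients of $G_{\Q,\Sigma}$ and $G_{\Q,\Sigma\cup Q_j}$ defined in Section \ref{sec:global}. The kernel of $\Pi_j\to\Pi$ is normally generated by the procyclic inertia groups at $Q_j$. By a Frattini argument, $\Pi_j$ is generated by these groups and lifts of generators of $\Pi$. So there are an integer $n$, elements $\tau_1,\dots,\tau_r\in\cF_n$, and surjections $\cF_n\to\Pi_j$ lifting one fixed surjection $\cF_n\to\Pi$, such that $\tau_i$ maps to a generator of inertia at $q_{i,j}$.

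Fix a non-principal ultrafilter on the indices $j$. Limits and the words ``almost all $j$'' refer to it. Let $\Pi_\infty$ be the quotient of $\cF_n$ by the group of limits $\lim g_j$ with $g_j\in\ker(\cF_n\to\Pi_j)$. Modulo any open normal subgroup of $\cF_n$, the groups $\Pi_\infty$ and $\Pi_j$ agree for almost all $j$. Passing to the limit, we obtain homomorphisms $G_v\to\Pi_\infty$ for $v\in\mathcal S$, and a surjection $\Pi_\infty\to\Pi$.

Let $R_\infty$ be the odd pseudo-deformation ring of $\Pi_\infty$. It surjects onto $R$, so we may view $\kc$ and $\kq$ as primes of $R_\infty$. Let $B$ be the CNL ring classifying an odd lift $\rho_B$ of $\rho_0$ on $\Pi_\infty$, together with matrices $g_v$ lifting the identity, for $v\in\mathcal S$. The representations $g_v^{-1}\rho_B|_{G_v}g_v$ define a map $R^\loc\to B$. The point $(\rho,(1)_v)$ defines a map $B\to\F[[z]]$, whose kernel $\kQ$ lies over $\kq$. Let $\cB$ be the completion of a strict henselization of $B_\kQ$.

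\begin{prop}\label{prop:generators}
There is a local $R^\loc$-algebra map
\[
A=R^\loc[[x_1,\dots,x_{2r+4}]]\to B
\]
with the following properties. The inverse image of $\kQ$ is not the maximal ideal. If $\cA$ is the completed strict henselization of $A$ at this prime, then $\Spec\cB\to\Spec\cA$ is finite, and injective on points of characteristic $2$.
\end{prop}

\begin{proof}
Choose $\gamma_j\in\Pi_j$ with image $\prod_{q\in Q_j}\rec_q(\sqrt2)$ in $\Pi_j^{\mathrm{ab}}$. Global reciprocity gives $\gamma_j^2\prod_{v\in\mathcal S}\rec_v(2)=1$ in $\Pi_j^{\mathrm{ab}}$. Put $\gamma=\lim\gamma_j$ and $u=\det\rho_B(\gamma)$. Then $u^2$ is the image of a unit $\lambda\in R^\loc$. So $B$ is an algebra over $R'=R^\loc[u]/(u^2-\lambda)$.

\textit{Step 1. The module $\widehat\Omega_{B/R'}\otimes_B\F[[z]]$ has rank $2r+4$.}

Put $O_k=\F[z]/z^k$. An $R'$-derivation $B\to O_k$ consists of a cocycle $\phi\in Z^1(\Pi_\infty,W_k)$ with $\tr\phi(\gamma)=0$, together with an element of $W_k$ with coboundary $\phi|_{G_v}$ for each $v\in\mathcal S$. For fixed $k$ and almost all $j$, we may replace $(\Pi_\infty,\gamma)$ by $(\Pi_j,\gamma_j)$. We may also assume that the Frobenius at $q_{i,j}$ agrees with $\sigma_i$ on $W_k$, on $\beta$, and on all cocycles in $Z^1(G_{\Q,\Sigma},W_k)$.

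Let $\Sel\subset H^1(G_{\Q,\Sigma\cup Q_j},W_k)$ consist of the classes trivial at $\mathcal S$. Let $\Sel'\subset\Sel$ be the kernel of $\phi\mapsto\tr\phi(\gamma_j)$. The module of derivations has length
\begin{equation}\label{eq:der}
3k+\len\Sel'+\sum_{v\in\mathcal S}\len H^0(G_v,W_k)+O(1).
\end{equation}
Here and below the error is bounded independently of $k$ and $j$.

The module $W_k$ is its own Cartier dual. The dual Selmer group $\Sel^\perp$ consists of the classes in $H^1(G_{\Q,\Sigma},W_k)$ trivial at $Q_j$. Each $\rho(\sigma_i)$ has distinct eigenvalues, so $\len W_k^{\sigma_i}=2k+O(1)$. The Greenberg--Wiles formula gives
\[
\len\Sel+\sum_{v\in\mathcal S}\len H^0(G_v,W_k)=\len\Sel^\perp+2rk+O(1).
\]
Let $b\in\bigoplus_{q\in Q_j}H^1(G_q,W_k)$ be the scalar Kummer class of $\sqrt2$. It is unramified, with Frobenius values $\beta(\sigma_i)$. By local class field theory, $\tr\phi(\gamma_j)$ is the Tate pairing of $\phi$ with $b$. By Poitou--Tate duality, an element $a\in O_k$ kills this functional on $\Sel$ if and only if $ab$ comes from $H^1(G_{\Q,\Sigma\cup Q_j},W_k)$. Such a global class is unramified at $Q_j$. Let $\mathrm{ev}_k$ be the analogue of $\mathrm{ev}$ with coefficients in $O_k$. The elements $a$ in question then form a module of length $\len\ker(\mathrm{ev}_k)-\len\Sel^\perp$. Therefore
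\[
\len\Sel'=\len\Sel-k+\len\ker(\mathrm{ev}_k)-\len\Sel^\perp.
\]
The modules $H^i(G_{\Q,\Sigma},W)$ are finitely generated, so Lemma \ref{lem:TW} gives $\len\ker(\mathrm{ev}_k)=2k+O(1)$. Hence \eqref{eq:der} equals $(3+2r-1+2)k+O(1)$, as claimed.

\textit{Step 2. Construction of the map.}

Choose $x_1,\dots,x_{2r+4}$ in the maximal ideal of $B$ whose differentials span $\widehat\Omega_{B/R'}\otimes k(\kQ)$. Put $A'=A[u]/(u^2-\lambda)$, and let $\kQ'\subset A'$ be the inverse image of $\kQ$. As $B/\varpi$ is finite over its subring of squares, its continuous and ordinary differentials agree. So $\Omega_{B/A'}\otimes k(\kQ)=0$.

In particular $\Omega_{k(\kQ)/k(\kQ')}=0$. Since $k(\kQ)$ is a local field of characteristic $2$, the field $k(\kQ')$ cannot be finite. So $\kQ'$ is not maximal, and the one-dimensional domain $B/\kQ$ is finite over $A'/\kQ'$. The extension $k(\kQ)/k(\kQ')$ is thus finite and separable. The vanishing of differentials now gives $\kQ'B_\kQ=\kQ B_\kQ$. Therefore $\cA[u]/(u^2-\lambda)\to\cB$ is surjective. Square roots are unique in a field of characteristic $2$, and the proposition follows.
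\end{proof}

\subsection{Patching}

\begin{prop}\label{prop:patch}
There is a prime $\kP\subset\kq$ of $R_\infty$, of dimension $4+2r$, such that $\kP\not\subset\kc$ and such that $d(I_\ell)$ has order $|\Delta_\ell|$ modulo $\kP$ for every $\ell\in\Sigma_1$.
\end{prop}

\begin{proof}
\textit{Step 1. Finite level.}

Write $Q_j$ also for the product of its elements, and put $Q_0=1$. Define
\[
\cH_j=\mathbf h(NQ_j)_{\bar\rho}\otimes_{\cO[\Delta_N],\xi}\cO\qquad(j\ge0).
\]
By Proposition \ref{prop:flat}, $\cH_j$ is flat over $\cO[\Delta_{Q_j}]$.

Cusp forms are dense in $\Spec\T$, so $\mathbf h(N)_{\bar\rho}$ has support $\Spec\T$. The module $\cH_0$ is $\cO$-flat, and the support of $\cH_0[1/2]$ is open and closed in $\Spec\T[1/2]$. Hence $\Supp\cH_0$ is a union of components of $\Spec\T$. It contains the whole special fibre, since $\Delta_N$ is a $2$-group. Thus $\dim(\cH_0)_\kq=3$, whereas $\kc\notin\Supp\cH_0$.

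Let $\widehat P$ be the pseudo-deformation ring of $\cF_n$, and put $P_y=\widehat P[[y_1,\dots,y_r]]$ and $\mathfrak a=(y_1,\dots,y_r)$. Let $P_y$ act on $\cH_j$ with $1+y_i$ acting as $d(\tau_i)$. This identifies $\cO[\Delta_{Q_j}]$ with $\cO[[y_1,\dots,y_r]]/\mathfrak b_j$, where $\mathfrak b_j\subset\mathfrak a$ tends to zero. Choose $\varphi_{i,j}\in\cF_n$ lifting the Frobenius at $q_{i,j}$, and put
\[
f_j=\prod_i\bigl(q_{i,j}\,t(\varphi_{i,j})^2-(q_{i,j}+1)^2d(\varphi_{i,j})\bigr)\in\widehat P,\qquad f=\lim f_j.
\]
Modulo $\kq$ we have $f=\prod_i\tr\rho(\sigma_i)^2$, so $f\notin\kq$.

The algebra $\cH_j/\mathfrak a$ is $\cO$-flat. It therefore acts faithfully on the corresponding classical forms of level $\Gamma_1(N)\cap\Gamma_0(Q_j)$. Its quotient acting on the forms which are old at every prime of $Q_j$ is
\[
\cH_0[U_1,\dots,U_r]/\bigl(U_i^2-t(\varphi_{i,j})U_i+d(\varphi_{i,j})\bigr)_i\cong\cH_0^{2^r}.
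\]
The remaining forms are Steinberg at some $q_{i,j}$, and $f_j$ kills them. So $f_j$ kills the kernel of the surjection $\cH_j/\mathfrak a\to\cH_0^{2^r}$.

By \eqref{eq:U}, $\cH_j$ is generated over $\widehat P$ by monomials of bounded degree in the $U_\ell$, $\ell|N$, times squarefree monomials in the $U_{q_{i,j}}$. These give presentations $\cH_j=P_y^a/\cN_j$ for $j\ge1$. Both $a$ and the kernel $\cN_0$ of the induced map $\widehat P^a\to\cH_0^{2^r}$ are independent of $j$. Denote images in $\widehat P^a=P_y^a/\mathfrak a$ by a bar. Then
\begin{equation}\label{eq:control}
f_j\cN_0\subset\overline\cN_j\subset\cN_0,\qquad\cN_j\cap\mathfrak aP_y^a=\mathfrak a\cN_j+\mathfrak b_jP_y^a.
\end{equation}
The last equality follows from flatness over $\cO[\Delta_{Q_j}]$.

\textit{Step 2. The limit.}

Let $\cN_\infty$ be the module of limits $\lim n_j$ with $n_j\in\cN_j$, and put $\cH_\infty=P_y^a/\cN_\infty$. A limit of elements killing the $\cH_j$ kills $\cH_\infty$. It follows that $\cH_\infty$ is a finite $R_\infty$-module on which $1+y_i$ acts as $d(\tau_i)$. It is also killed by $1-t(\tau_i)+d(\tau_i)$, because inertia at $q$ has a fixed vector at level $\Gamma_1(q)$. By \eqref{eq:control},
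\begin{equation}\label{eq:fibre}
(\cH_\infty/\mathfrak a)[1/f]\cong\cH_0^{2^r}[1/f].
\end{equation}

We claim that $f$ kills the first Koszul homology
\[
H_1(y;\cH_\infty)=(\cN_\infty\cap\mathfrak aP_y^a)/\mathfrak a\cN_\infty.
\]
Let $n_\infty=\lim n_j$ with $\bar n_\infty=0$. Fix generators $e_\mu$ of $\cN_0$. The elements $\bar n_j\in\cN_0$ tend to zero. By the Artin--Rees lemma, we can write $\bar n_j=\sum_\mu c_{j,\mu}e_\mu$ with $c_{j,\mu}\to0$ in $\widehat P$. Lift $f_je_\mu$ to $e_{j,\mu}\in\cN_j$. By \eqref{eq:control},
\[
f_jn_j-\sum_\mu c_{j,\mu}e_{j,\mu}\in\mathfrak a\cN_j+\mathfrak b_jP_y^a.
\]
Since $P_y^a$ is compact, passing to the limit gives $fn_\infty\in\mathfrak a\cN_\infty$. This proves the claim.

So $y_1,\dots,y_r$ is a regular sequence on $(\cH_\infty)_\kq$. By \eqref{eq:fibre}, this module has dimension $3+r$. Choose a prime $\kP_1\subset\kq$ in its support with $\dim R_\infty/\kP_1=4+r$. The prime $\kc$ contains the elements $d(\tau_i)-1$, does not contain $f$, and is not in $\Supp\cH_0$. By \eqref{eq:fibre}, $\kP_1\not\subset\kc$.

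\textit{Step 3. Twisting.}

The limit of the characters $\Pi_j\to\Delta_{Q_j}$ is a character $\theta:\Pi_\infty\to\Z_2^r$. It sends the $\tau_i$ to a basis, and it is trivial on $c$ and on the inertia groups at $\Sigma$. Twist the pseudo-representation over $R_\infty/\kP_1$ by the tautological character $[\theta]$. This gives a map
\[
R_\infty\to T'=(R_\infty/\kP_1)[[\Z_2^r]].
\]
Let $\kP$ be its kernel. Then $\kP\subset\kP_1\subset\kq$. For $\ell\in\Sigma_1$, the character $d|_{I_\ell}$ modulo $\kP$ is given by $\xi$, so it has the required order.

The element $[\theta(\tau_i)]$ is a root of the characteristic polynomial of $\tau_i$ for the twisted pseudo-representation. Over $\Spec R$ this polynomial is $(X-1)^2$. So any prime of $T'$ lying over a point of $\Spec R$ contains the augmentation ideal of $\Z_2^r$, and that point then contains $\kP_1$. Applied to the closed point, this shows that $T'$ is finite over $R_\infty$. Hence $\dim R_\infty/\kP=4+2r$. Applied to $\kc$, together with lying over, it shows that $\kP\subset\kc$ would imply $\kP_1\subset\kc$. So $\kP\not\subset\kc$.
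\end{proof}

\subsection{Components of characteristic two}

\begin{proof}[Proof of Theorem \ref{thm:vertical}]
Consider the $R_\infty$-scheme of representations of $\Pi_\infty$ which induce the universal pseudo-representation. It is of finite type, and it is a $\mathrm{PGL}_2$-torsor over the absolutely irreducible locus. The ring $B$ is a power series ring in $4s$ variables over its completed local ring at $\rho_0$. For these facts see \cite[Corollary 2.23]{Che14} and \cite[Section 3]{WE18}.

Since $\rho_\kq$ is irreducible, $(R_\infty)_\kq\to\cB$ is faithfully flat. By the dimension formula and excellence, a prime of $B$ contained in $\kQ$ and minimal over $\kP B$ has dimension $(4+2r)+3+4s$. So $\cB$ has a prime $\widetilde\kP\supset\kP\cB$ of dimension $4s+2r+6$. It also has a prime $\widetilde\kc$ lying over $\kc$.

Let $\kP_0$ and $\kc_0$ be their images in $\Spec\cA$, with $\cA$ as in Proposition \ref{prop:generators}. By finiteness, $\dim\cA/\kP_0=4s+2r+6$. On the other hand, $\cA$ was formed at a non-maximal prime of $A$, so \eqref{eq:dimloc} gives
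\[
\dim\cA/\varpi\le(4s+2)+(2r+4)-1=4s+2r+5.
\]
Hence $\kP_0$ is a minimal prime of $\cA$ and $\varpi\notin\kP_0$.

The map $R^\loc\to\cA$ is regular, as $A$ is excellent. The other hypotheses of Lemma \ref{lem:ihara} hold by Proposition \ref{prop:patch} and Lemma \ref{lem:point}(1). So $\kP_0\subset\kc_0$. By going up, some prime containing $\widetilde\kP$ lies over $\kc_0$. By the injectivity in Proposition \ref{prop:generators}, this prime is $\widetilde\kc$. Therefore $\kP\subset\kc$, contrary to Proposition \ref{prop:patch}.
\end{proof}

\section{The big $R=\T$ theorem and its applications}\label{sec:end}

\subsection{The case $F=\Q$}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Every irreducible component of $\Spec R$ lies in $\Spec\T$. For odd $p$ this is Theorem \ref{thm:odd}. For $p=2$ it follows from Proposition \ref{prop:horizontal} and Theorem \ref{thm:vertical}. So the surjection $R\to\T$ has nilpotent kernel. By Proposition \ref{prop:T-components}, $R$ has dimension $4$ and is generically reduced. By Theorem \ref{thm:structure}(3), it is Gorenstein, so it has no embedded primes. Thus $R$ is reduced and $R\cong\T$. Flatness and the density of modular points hold for $\T$ by construction.
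\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:weight-one}]
The representation $\rho$ defines a point of $R$ for suitable $\Sigma$ and $\bar\rho$. By Theorem \ref{thm:main} and Lemma \ref{lem:small}, cusp forms of level $N$ and weight at least $2$ are dense in $\Spec R$. They occur in the completed cohomology of modular curves at one tame level. So every point of $R$ is a point of the Hecke algebra of that completed cohomology, as in \cite[Section 5.4]{Zha25}. Thus $\rho$ is pro-modular in the sense of \cite[Definition 6.1.2]{Pan22b}. An irreducible pro-modular representation which is Hodge--Tate of weights $\{0,0\}$ comes from a form of weight one. This is \cite[Theorem 6.4.7]{Pan22b}, extended to all residual representations at $p=2,3$ in \cite[Theorem 7.3]{PT21}.
\end{proof}

\subsection{The case $F\ne\Q$}

\begin{proof}[Proof of Corollary \ref{cor:totally-real}]
Twisting gives $R_F\cong R_F^\chi\widehat\otimes_\cO\cO[[G^{\mathrm{ab}}_{F,\Sigma}(p)]]$. The group has rank one, since Leopoldt's conjecture holds for abelian fields. By Theorem \ref{thm:structure}(1), every component of $\Spec R_F^\chi$ has dimension at least $1+2[F:\Q]$.

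By \cite[Theorem 5.5.1]{Zha25}, all such components have dimension exactly $1+2[F:\Q]$ and lie in $\Spec\T_\psi(U^p)_{\mathfrak m}$. The proof of that theorem also gives a regular point of $\Spec R^\chi_F$ on each of them. By Theorem \ref{thm:structure}(3), $R_F$ is Gorenstein, and by flat descent so is $R_F^\chi$. Being generically reduced, $R_F^\chi$ is reduced. Its surjection onto $\T_\psi(U^p)_{\mathfrak m}$ has nilpotent kernel, and is therefore an isomorphism.
\end{proof}

\end{document}
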